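\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Wr}{\mathcal W}
\newcommand{\ran}{\operatorname{ran}}

\title[Self-similar blow up of exact codimension]{Self-similar blow up of exact codimension for the energy supercritical semilinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study $\Phi_{tt}-\Delta\Phi=|\Phi|^{p-1}\Phi$ in every dimension $d\ge3$, for every $p$ between the Sobolev and the Joseph--Lundgren exponents. The smooth radial self-similar profiles of large amplitude form, up to sign, a single sequence $u_n$. We prove that $u_n$ has exactly $n$ unstable modes besides those of the Poincar\'e group. As a consequence it is the blow up profile of a manifold of non-radial finite energy data of codimension exactly $n$. Neither the upper bound on $p$ nor the largeness of $n$ can be removed in general.
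\end{abstract}
\maketitle

\textbf{Keywords:} Semilinear wave equation, Self-similar blow up, Energy supercritical, Resonances, Exact codimension

\section{Introduction}

\subsection{Setting of the problem}
This paper concerns singularity formation for
\begin{equation}\label{NLW}
\Phi_{tt}-\Delta\Phi-|\Phi|^{p-1}\Phi=0,\qquad (t,x)\in\R\times\R^d,\quad d\ge3 .
\end{equation}
The scaling of the equation is described by
$$\alpha=\frac2{p-1},\qquad s_c=\frac d2-\alpha,\qquad \Lambda=\alpha+y\cdot\nabla ,$$
and the energy supercritical case is $s_c>1$. The function $(T-t)^{-\alpha}u(\rho)$, where $\rho=|y|$ and $y=x/(T-t)$, solves \eqref{NLW} if and only if
\begin{equation}\label{profile}
(1-\rho^2)u''+\Big[\frac{d-1}\rho-2(1+\alpha)\rho\Big]u'-\alpha(1+\alpha)u+|u|^{p-1}u=0 .
\end{equation}
Large solutions of \eqref{profile} are governed by two stationary states. The first is the singular solution $u_\infty=b\rho^{-\alpha}$, with $b^{p-1}=\alpha(d-2-\alpha)$. The second is the radial soliton $Q$, defined by $\Delta Q+Q^p=0$ and $Q(0)=1$. The soliton oscillates around $u_\infty$ at infinity in the range \cite{JL}
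\begin{equation}\label{range}
p_S:=\frac{d+2}{d-2}<p<p_{JL}:=\begin{cases}\infty&d\le10,\\ 1+\frac4{d-4-2\sqrt{d-1}}&d\ge11,\end{cases}
\end{equation}
and the frequency in $\log\rho$ is $\omega=\sqrt{d-1-(s_c-2)^2}$.

We ask which smooth profiles this oscillation produces, and how many conditions finite energy data must satisfy in order to blow up with one of them.

\subsection{Existence of self-similar profiles}
Infinitely many smooth profiles were found by Bizo\'n, Maison and Wasserman \cite{BMW} for $d=3$ and odd $p\ge7$, and by Dai and Duyckaerts \cite{DD} for $1<s_c\le\frac32$. For $1<s_c<\frac32$, Kim \cite{Kim} obtained them by matching $Q$ with $u_\infty$, as was done for the heat equation in \cite{CRS}. The numerics of Kycia \cite{Ky} suggest that they exist in all of \eqref{range}; see also \cite{DD,SSW}. The following statement provides the profiles whose stability we study, and fixes their numbering.

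\begin{theorem}[Existence and classification of large profiles]\label{T1}
Assume \eqref{range} and let $K=\lfloor\max(s_c-\frac32,0)\rfloor$. There are $N\in\mathbb N$ and positive radial solutions $u_n\in C^\infty(\R^d)$ of \eqref{profile}, $n\ge N$, with the following properties.

\noindent\emph{(i) Concentration.} If $u_n(0)=\mu_n^{-\alpha}$, then $\mu_ne^{n\pi/\omega}$ has a positive limit, and
$$\lim_{n\to\infty}\ \sup_{\rho\ge0}\Big|\frac{u_n(\rho)}{\mu_n^{-\alpha}Q(\rho/\mu_n)}-1\Big|=0 .$$
\emph{(ii) Zeros.} $\Lambda u_n$ has exactly $n-K$ zeros in $(0,1)$, and it changes sign exactly $n-2\lfloor K/2\rfloor$ times in $(0,\infty)$. If $s_c<\frac72$, and so whenever $d\le7$, it has exactly $n$ zeros in $(0,\infty)$.

\noindent\emph{(iii) Uniqueness.} Every radial solution of \eqref{profile} which is smooth on the closed unit ball, and has $|u(0)|$ large enough, is one of the $\pm u_n$.
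\end{theorem}

By (ii) and (iii), these are the profiles of \cite{Kim}, with the same index, when $s_c<\frac32$ and $n$ is large.

\subsection{Non-linear stability}
The constant profile is stable without symmetry assumptions \cite{DS,Os}. Non-radial stability of codimension one is known for two explicit profiles, with $(d,p)=(7,3)$ in \cite{GS} and $(d,p)=(9,2)$ in \cite{CGS}. For the profiles $u_n$, Kim \cite{Kim} adapted the framework of \cite{MRRS} and proved stability with some finite codimension when $d=3$. The value of the codimension is left there as a spectral problem. It is known for the heat equation in dimension three \cite{CRS}, where the linearized operator is self-adjoint; see \cite{LSZ} for the Keller--Segel system. We solve the spectral problem for \eqref{NLW} in the whole range \eqref{range}.

In the variables $\tau=\log\frac T{T-t}$, $y=\frac{x-x_0}{T-t}$, the pair $((T-t)^\alpha\Phi,(T-t)^{\alpha+1}\Phi_t)$ solves an autonomous system. A profile $u$ gives the equilibrium $(u,\Lambda u)$, and the linearization there is
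$$\mathcal M=\begin{pmatrix}-\Lambda&1\\ \Delta+pu^{p-1}&-\Lambda-1\end{pmatrix}.$$
We regard $\mathcal M$ as the generator of the linearized flow on $\mathbb H^k_R=H^k(B_R)\times H^{k-1}(B_R)$, where $R\ge1$ and $k>\frac d2$ is an integer. Let $\Theta(z)$ be a continuous determination of $\arg\Gamma(z+i\omega)$ for $z\in\R$. From now on $N=N(d,p)$ is taken large enough.

\begin{theorem}[The unstable spectrum]\label{T2}
Assume \eqref{range} and let $u=u_n$, $n\ge N$. The spectrum of $\mathcal M$ in $\{\Re\lambda\ge0\}$ consists of the following semisimple eigenvalues:
\begin{itemize}
\item $0$, with multiplicity $d$, coming from the Lorentz boosts;
\item $1$, with multiplicity $d+1$, coming from the translations in space and time;
\item $n$ simple eigenvalues $1<\lambda_{n,1}<\dots<\lambda_{n,n}$, with radial eigenfunctions.
\end{itemize}
For fixed $j$, $\lambda_{n,j}$ tends as $n\to\infty$ to the unique solution $\lambda_j$ of
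\begin{equation}\label{quant}
\Theta(\lambda_j+1-s_c)=\Theta(2-s_c)+j\pi .
\end{equation}
\end{theorem}

To reach finite energy we dampen the tail of the profile, as in \cite{MRRS,Kim}. Fix $n_p\ge d$ and a smooth radial function $0<\eta\le1$ equal to $1$ for $|x|\le1$ and to $|x|^{-n_p}$ for $|x|\ge2$. Set
$$\eta_L=\eta(\cdot/L),\qquad P_n=(u_n,\Lambda u_n),\qquad P_n^D=\eta_LP_n .$$
The data are taken in the Banach space $\mathbb X\subset H^{k+1}(\R^d)\times H^k(\R^d)$ of real pairs with
$$\|Z\|_{\mathbb X}=\sup_{x\in\R^d}\langle x\rangle^{n_p+\alpha}\|Z\|_{(H^{k+1}\times H^k)(B(x,1))}<\infty .$$
For small $a\in\R^d$, let $u_{n,a}$ be the profile obtained from $u_n$ by the Lorentz boost of velocity $a$.

\begin{theorem}[Non-linear stability of codimension $n$]\label{T3}
Assume \eqref{range}, and let $n\ge N$ and $k>\frac d2$. Let $R$ be large and $L\ge2R$. There are a neighbourhood $\mathcal O$ of $P_n^D$ in $\mathbb X$, a $C^1$ submanifold $\Sigma_n\subset\mathcal O$ of codimension $n$ through $P_n^D$, and $\delta_0>0$, such that the following holds.

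\noindent\emph{(a)} For data $(\Phi,\Phi_t)(0)\in\Sigma_n$ there is $(T,x_0,a)$ close to $(1,0,0)$ such that the solution exists in $C([0,T),H^k\times H^{k-1})$ and
\begin{equation}\label{pointwise}
\Phi(t,x)\simeq\eta_L(x)\,(T-t+|x-x_0|)^{-\alpha}\quad\text{on }[0,T)\times\R^d .
\end{equation}
In particular the blow up is of Type I and occurs only at $x_0$. Write
$$(\Phi,\Phi_t)=\Big(\frac{u_{n,a}+\Psi}{(T-t)^\alpha},\frac{\Lambda u_{n,a}+\Omega}{(T-t)^{\alpha+1}}\Big)\Big(t,\frac{x-x_0}{T-t}\Big).$$
Then, as $t\to T$:
\begin{enumerate}
\item \emph{Subcritical norms.} $\|\Phi\|_{\dot H^s}$ stays bounded for $0\le s<s_c$, and so does $\|\Phi_t\|_{\dot H^{s-1}}$ for $1\le s<s_c$.
\item \emph{Critical norm.} $(\|\Phi\|^2_{\dot H^{s_c}},\|\Phi_t\|^2_{\dot H^{s_c-1}})/|\log(T-t)|$ has a limit in $(0,\infty)^2$.
\item \emph{Supercritical norms.} $\|\Psi\|_{\dot H^s}+\|\Omega\|_{\dot H^{s-1}}\to0$ for $s_c<s\le k$.
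\end{enumerate}
\emph{(b)} Conversely, take data in $\mathcal O$. Suppose that for some $(T,x_0)$ within $\delta_0$ of $(1,0)$ the solution exists in the cone $|x-x_0|<R(T-t)$, and that in similarity variables it stays within $\delta_0$ of $P_n$ in $\mathbb H^k_R$. Then the data belong to $\Sigma_n$.
\end{theorem}

One would like to remove the conditions $p<p_{JL}$ and $n\ge N$. Both are needed.

\begin{theorem}[Necessity of the restrictions]\label{T4}
\emph{(i)} Let $p\ge p_{JL}$, and let $u\not\equiv0$ be a solution of \eqref{profile} which is regular at the origin. Then $\Lambda u$ has no zero in $[0,1)$.

\noindent\emph{(ii)} Let $d\ge5$, let $n\ge3$ be odd, and let $p>p_S$ be close enough to $p_S$. There are positive analytic solutions of \eqref{profile} on $[0,1]$ for which $\Lambda u$ has exactly $n$ zeros in $(0,1)$. For each of them, $\mathcal M$ on $\mathbb H^k_1$ has $n$ radial eigenvalues in $(1,\infty)$, and in addition $d$ independent non-radial eigenfunctions with a real eigenvalue $\lambda>\frac12$, $\lambda\ne1$. In particular $N(d,p)\to\infty$ as $p\downarrow p_S$.
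\end{theorem}

\noindent{\bf Comments on the results}

\smallskip
\noindent\emph{1. The spectral problem.} Inside the light cone, the eigenvalues with $\Re\lambda>s_c-\frac12$ are bound states of a Schr\"odinger operator, and Sturm's theorem counts them. This reduction is well known, see for instance \cite{BBMW}. The limit $n\to\infty$ of such bound states has been studied for wave maps and Yang--Mills fields in \cite{DA,Bi}. The eigenvalues in the strip $0\le\Re\lambda\le s_c-\frac12$ are resonances instead, and they could a priori be complex or non-radial. We confine them to a bounded set of frequencies and angular momenta, uniformly in $n$. We then pass to the limit in the Jost function, and the limit has only real zeros. The shift $K$ is due to the resonances.

\smallskip
\noindent\emph{2. Regularity of the nonlinearity.} The restriction to $d=3$ in \cite{Kim} comes from the limited smoothness of $|\Phi|^{p-1}\Phi$ at $0$. Our solutions stay positive, and all estimates are made on bounded regions where the nonlinearity is smooth. The cone is treated in the manner of \cite{DS,GS,Os}, and its exterior by finite speed of propagation. A general study of such exterior regions is \cite{KK}.

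\smallskip
\noindent\emph{3. Manifold structure of the initial data.} The manifold $\Sigma_n$ is transversal to $n$ fixed pairs in $C_c^\infty$, namely cut-offs of the radial unstable eigenfunctions. Every small perturbation of $P_n^D$ is brought to $\Sigma_n$ by a unique small combination of them, so smooth perturbations give smooth data. Taking $L$ large corresponds by scaling to taking $T$ small in \cite{Kim}.

\smallskip
\noindent\emph{4. What is not proved.} Our $N$ is not explicit. For $d=3,4$ we do not decide whether Theorem \ref{T2} extends to all $n\ge1$.

\section{Notations}\label{S2}

We write $\Wr(f,g)=fg'-f'g$, and $\nabla^j$ is the tensor of all derivatives of order $j$. In Sections \ref{S3}--\ref{S6} implicit constants do not depend on $\mu$ or $n$. Put
$$\sigma=s_c-1,\qquad m=b^{p-1}=\alpha(\alpha+2\sigma),\qquad f(v)=|v|^{p-1}v-mv .$$
Then $d=2\alpha+2\sigma+2$, $\omega^2=pm-\frac{(d-2)^2}4$ and $f'(b)=\sigma^2+\omega^2$. We use the coordinates
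$$\xi=1/\rho,\qquad\text{and for }\rho<1:\quad\rho=\tanh r,\quad\zeta=e^{-2r}.$$

\noindent\underline{\emph{Profile equation}}. For $v=\rho^\alpha u$, viewed as a function of $\xi$, equation \eqref{profile} reads
\begin{equation}\label{veq}
(\xi^2-1)v''+(1-2\sigma)\xi v'+f(v)=0,\qquad\text{and}\qquad\Lambda u=-\xi^{1+\alpha}v' .
\end{equation}
As in \cite{BMW,DD} we use the Lyapunov function
\begin{equation}\label{energy}
E=\tfrac12(\xi^2-1)v'^2+\int_0^vf,\qquad\frac{dE}{d\xi}=2\sigma\xi v'^2 .
\end{equation}
If $u$ is regular at the origin and $u(0)>0$, then $E\to0$ as $\xi\to\infty$. Hence $E<0$, and $v$ exists and is positive and bounded on $1<\xi<\infty$.

\smallskip
\noindent\underline{\emph{Mode equation}}. The first component $\psi$ of an eigenfunction of $\mathcal M$ solves
\begin{equation}\label{mode}
\mathcal A_\lambda\psi:=\big[\Delta+pu^{p-1}-(\Lambda+\lambda+1)(\Lambda+\lambda)\big]\psi=0,
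\end{equation}
and the second component is $(\Lambda+\lambda)\psi$. The parameters $\lambda,z,\kappa$ are always related as below, and we set
$$z=\lambda-\sigma,\qquad\kappa=z-\tfrac12,\qquad\nu_\ell=\ell+\tfrac{d-2}2,\qquad U=pv^{p-1}.$$
Let $\psi$ be $\psi(\rho)$ times a spherical harmonic of degree $\ell$. For $F(\xi)=\rho^{\alpha+\lambda}\psi(\rho)$, equation \eqref{mode} becomes
\begin{equation}\label{Feq}
(\xi^2-1)F''+(2z+1)\xi F'+(z^2-\nu_\ell^2+U)F=0 .
\end{equation}
For $\phi(r)=(\sinh r)^{-\kappa}F=(\cosh r)^{-\kappa}\rho^{\frac{d-1}2}\psi$ it becomes
\begin{equation}\label{schr}
(\mathcal H_\ell+\kappa^2)\phi=0,\qquad\mathcal H_\ell=-\partial_r^2+W_\ell,\qquad W_\ell=\frac{\nu_\ell^2-\frac14-U}{\sinh^2r}.
\end{equation}
More precisely, $(\mathcal H_\ell+\kappa^2)\phi=-(\cosh r)^{-\kappa-2}\rho^{\frac{d-1}2}\mathcal A_\lambda\psi$ for every $\psi$. The \emph{regular solution} $\phi_\kappa$ of \eqref{schr} is the one asymptotic to a given nonzero multiple of $r^{\nu_\ell+1/2}$ at $0$. It is entire in $\kappa$. The symmetries of \eqref{NLW} give the following solutions of \eqref{mode}:
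\begin{equation}\label{sym}
\Lambda u\ \ (\ell=0,\ \lambda=1),\qquad\partial_iu\ \ (\ell=1,\ \lambda=1),\qquad y_i\Lambda u-\partial_iu\ \ (\ell=1,\ \lambda=0).
\end{equation}

\section{Construction of exterior solutions}\label{S3}

We assume \eqref{range} everywhere except in Appendix \ref{AB}.

\subsection{Fundamental solutions}
For $u=u_\infty$ we have $U=pm$, so $W_\ell=(\gamma_\ell^2-\frac14)/\sinh^2r$ with
$$\gamma_0=i\omega,\qquad\gamma_1=\sigma-1,\qquad\gamma_\ell=\sqrt{(\sigma-1)^2+(\ell-1)(\ell+d-1)}\quad(\ell\ge2).$$
Note that $\gamma_1>-1$ may be negative. Since $\gamma_2^2-\sigma^2=2\alpha+4$,
\begin{equation}\label{gam}
\gamma_\ell>\max(\sigma,|\gamma_1|)\qquad\text{for }\ell\ge2 .
\end{equation}
Let $\mathbf F(a_1,a_2;c;x)={}_2F_1(a_1,a_2;c;x)/\Gamma(c)$.

\begin{lemma}[Fundamental solutions]\label{fund}
For $\Re\gamma>-1$, equation \eqref{schr} with potential $(\gamma^2-\frac14)/\sinh^2r$ has the solutions
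$$J^\gamma_\kappa=(2\sinh r)^{-\kappa}\,\mathbf F\big(z+\gamma,z-\gamma;z+\tfrac12;\tfrac{1-\xi}2\big),\qquad E_\kappa^\gamma=r^{\frac12+\gamma}(1+O_{r\to0}(r^2)).$$
They are entire in $\kappa$, the expansion at $0$ characterizes $E^\gamma_\kappa$, and
\begin{equation}\label{wr}
\Wr(J^\gamma_\kappa,E^\gamma_\kappa)=\frac{2^{\gamma+\frac12}\,\Gamma(1+\gamma)}{\sqrt\pi\ \Gamma(z+\gamma)} .
\end{equation}
\end{lemma}
\begin{proof}
With $\nu_\ell^2-U=\gamma^2$, \eqref{Feq} is the hypergeometric equation in $\frac{1-\xi}2$. The function $E^\gamma_\kappa$ is the Frobenius solution at $0$; it is unique because $2+\Re\gamma>|\Re\gamma|$. For $\gamma>0$ and $z>0$, the behaviour of $\mathbf F$ at $-\infty$ \cite[15.3.7]{AS} and the duplication formula give
$$J^\gamma_\kappa\sim\frac{2^{\gamma-\frac12}\Gamma(\gamma)}{\sqrt\pi\,\Gamma(z+\gamma)}\,r^{\frac12-\gamma}\qquad(r\to0).$$
This gives \eqref{wr}, and the general case follows by analytic continuation.
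\end{proof}

For real $z$ we set
$$F_z(\xi)=\mathbf F\big(z+i\omega,z-i\omega;z+\tfrac12;\tfrac{1-\xi}2\big)=\sum_{j\ge0}\frac{|(z+i\omega)_j|^2}{j!\,\Gamma(z+\frac12+j)}\Big(\frac{1-\xi}2\Big)^j .$$
This function is never identically zero, and $F_z'=-\frac12(z^2+\omega^2)F_{z+1}$. By \eqref{wr} with $\gamma=\pm i\omega$, there are $c(z)>0$ and a constant $\theta_0$ such that
\begin{equation}\label{Jas}
J^{i\omega}_\kappa=c(z)\,r^{\frac12}\big[\cos\big(\omega\log\tfrac1r+\theta_0-\Theta(z)\big)+O(r^2)\big].
\end{equation}
This holds locally uniformly in $z$ and can be differentiated in $r$. We call $r_0$ \emph{admissible for $z$} if the argument of the cosine at $r_0$ lies in $\pi\Z$. Finally,
\begin{equation}\label{theta}
\Theta'(z)=\sum_{j\ge0}\frac\omega{(z+j)^2+\omega^2}>0,\qquad\Theta(z+1)-\Theta(z)=\int_z^\infty\frac{\omega\,dx}{x^2+\omega^2}\in(0,\pi),
\end{equation}
and so $\Theta(z)\to\infty$ as $z\to\infty$.

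\begin{lemma}[Counting the zeros]\label{zeros}
Let $K(z)$ be the number of integers $j\ge0$ with $z+j\le-\frac12$. In particular $K(1-\sigma)=K$.

\noindent\emph{(i)} $F_z(0)>0$. The number of sign changes of $F_z$ at points of $(0,1]$ is $K(z)\bmod2$. If $K(z)\le1$, it has no other zero in $(0,1]$.

\noindent\emph{(ii)} There is a constant $C_0$ such that, for every $z$ and every small admissible $r_0$, the number of zeros of $J^{i\omega}_\kappa$ in $(r_0,\infty)$ is
$$I(z,r_0)=\tfrac1\pi\big(\omega\log\tfrac1{r_0}-\Theta(z)\big)-K(z)+C_0 .$$
\end{lemma}
\begin{proof}
(i) Gauss's second theorem \cite[15.1.24]{AS} gives $F_z(0)=\sqrt\pi\,|\Gamma(\frac{z+1+i\omega}2)|^{-2}$. At a critical point, $(1-\xi^2)F_z''=(z^2+\omega^2)F_z$. So $|F_z|$ has no positive local maximum in $(0,1)$, and $F_z$ has at most one zero there, which is simple. By the series, $F_z$ has the sign $(-1)^{K(z)}$ just to the right of $1$. It is nonzero at $1$ unless $z+\frac12$ is a nonpositive integer. In that case it vanishes at $1$ to order $K(z)$ and is positive just to the left. The claim follows.

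(ii) By \eqref{Jas}, $M(z)=I(z,r_0)-\frac1\pi(\omega\log\frac1{r_0}+\theta_0-\Theta(z))$ is an integer that does not depend on the small admissible $r_0$. The zeros $\xi_1(z)<\xi_2(z)<\dots$ of $F_z$ in $(1,\infty)$ satisfy
$$\omega\log\xi_j(z)+\theta_0=\Theta(z)+\pi\big(j-\tfrac12-M(z)\big)+o_{j\to\infty}(1).$$
For $z>-\frac12$ we have $F_z(1)>0$, and the zeros are simple. Hence $M$ is continuous on $(-\frac12,\infty)$, and so constant there.

Let $z\le-\frac12$. Every critical point of $F_z$ in $(1,\infty)$ is a strict local maximum of $|F_z|$, so zeros and critical points alternate. The series shows that $F_zF_z'>0$ just to the right of $1$, so a critical point comes first. Thus $\xi_j(z+1)<\xi_j(z)<\xi_{j+1}(z+1)$. Letting $j\to\infty$,
$$0\le\Theta(z)-\Theta(z+1)+\pi\big(M(z+1)-M(z)\big)\le\pi .$$
By \eqref{theta}, $M(z)=M(z+1)-1$. Therefore $M+K$ is constant on $\R$.
\end{proof}

\subsection{Exterior solutions}
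The exponents of \eqref{veq} at $\xi=1$ are $0$ and $\sigma+\frac12$, and the second may be an integer. To treat all cases together we parametrize solutions by a Taylor coefficient of high order.

\begin{proposition}[Exterior solutions]\label{ext}
There is a smooth family $v^\varepsilon=b+\varepsilon F_{-\sigma}+O(\varepsilon^2)$, $|\varepsilon|\ll1$, of real solutions of \eqref{veq}, bounded and holomorphic in $|\xi-1|<\frac85$. Moreover:

\noindent\emph{(i)} for $\varepsilon\ne0$, $(v^\varepsilon)'$ vanishes at $\xi=1$ to the same order as $F_{1-\sigma}$;

\noindent\emph{(ii)} every solution $v\in C^\infty([1,2])$ with $(v,v')(2)$ close enough to $(b,0)$ is one of the $v^\varepsilon$.
\end{proposition}
\begin{proof}
\textbf{Step 1} (Existence). Write $v=b+h$ with $h=\sum h_j(\frac{1-\xi}2)^j$. Let $\mathcal B_i$ be the space of such real series with $\sum(1+j)^i(\frac45)^j|h_j|<\infty$. Equation \eqref{veq} is $\mathcal Lh+\mathcal N(h)=0$, where $\mathcal N(h)=f(b+h)-f'(b)h$ is analytic and quadratically small near $0$ in the algebra $\mathcal B_0$, and
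\begin{equation}\label{rec}
(\mathcal Lh)_j=\big((j-\sigma)^2+\omega^2\big)h_j-(j+1)\big(j+\tfrac12-\sigma\big)h_{j+1}.
\end{equation}
Fix an integer $j_0>\sigma$. The map $h\mapsto(\mathcal Lh,h_{j_0})$ is an isomorphism from $\mathcal B_2$ to $\mathcal B_0\times\R$. Indeed, for $j<j_0$ we solve \eqref{rec} for $h_j$, whose coefficient is at least $\omega^2$. For $j\ge j_0$ we solve it for $h_{j+1}$; the ratio of the two coefficients tends to $1<\frac54$, which gives the bound in $\mathcal B_2$. The kernel of $\mathcal L$ is spanned by $F_{-\sigma}$. The implicit function theorem gives the family, with $\varepsilon$ proportional to $h_{j_0}$.

\textbf{Step 2} (Proof of (i)). The functions $(v^\varepsilon)'/\varepsilon$ tend to a nonzero multiple of $F_{1-\sigma}$. This suffices unless $F_{1-\sigma}(1)=0$. In that case $i=\sigma-\frac12$ is a positive integer, and it is the order of the zero. The equations of index $0,\dots,i$ then involve only $h_0,\dots,h_i$, and their linear part is triangular and invertible. So $h_0=\dots=h_i=0$ for small $\varepsilon$, and (i) follows.

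\textbf{Step 3} (Proof of (ii)). The point $b$ is a strict local minimum of $\int_0^vf$. By \eqref{energy}, $\|h\|_{L^\infty[1,2]}$ is therefore small. Differentiating \eqref{veq} $j=j_0$ times gives
$$\big((\xi^2-1)^{j+\frac12-\sigma}h^{(j+1)}\big)'=-(\xi^2-1)^{j-\frac12-\sigma}\big[j(j-2\sigma)h+f(b+h)\big]^{(j)} .$$
Integrate from $1$, and use Moser's inequality $\|f(b+h)\|_{C^j}\lesssim\|h\|_{C^j}$, valid for $|h|\le b/2$. We get $\|h^{(j+1)}\|_{L^\infty}\lesssim\|h\|_{C^j}$. By interpolation, $\|h\|_{C^{j+1}}\lesssim\|h\|_{L^\infty}$.

Thus the Taylor coefficients $h_0,\dots,h_{j_0}$ are small. The equations of index less than $j_0$ determine them in terms of $h_{j_0}$, by the implicit function theorem in $\R^{j_0}$. The other equations determine the remaining coefficients. Hence $w=v-v^\varepsilon$ is flat at $\xi=1$ for some small $\varepsilon$. The vector $\mathbf w=(w,(\xi-1)w')$ satisfies $(\xi-1)|\mathbf w'|\lesssim|\mathbf w|$, so $w=0$ by Gronwall's lemma.
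\end{proof}

\section{Construction of interior solutions}\label{S4}

Let $u_{[\mu]}$ be the regular solution of \eqref{profile} on $[0,1)$ with value $\mu^{-\alpha}$ at $0$, and let $v_{[\mu]}=\rho^\alpha u_{[\mu]}$. The function $w(X)=\mu^\alpha u_{[\mu]}(\mu X)$ solves
\begin{equation}\label{inner}
\Delta w+w^p=\mu^2\Lambda(\Lambda+1)w,\qquad w(0)=1 .
\end{equation}
By the usual integral equation at the origin, $w$ depends smoothly on $\mu^2$, and $w\to Q$ in $C^\infty_{\rm loc}$ as $\mu\to0$. Put $q=X^\alpha Q$. We recall that $Q>0$, $Q'<0$ for $X>0$, and $(q,Xq')\to(b,0)$ at infinity; see \cite{JL} or \cite[Section 2.2]{DD}.

The \emph{amplitude} $\mathbf a=(a_+,a_-)$ of a function $\phi(r)$ is defined by
$$r^{-\frac12}\phi=a_+r^{i\omega}+a_-r^{-i\omega},\qquad r\partial_r(r^{-\frac12}\phi)=i\omega(a_+r^{i\omega}-a_-r^{-i\omega}).$$
Suppose that $\phi$ solves \eqref{schr} with $\ell=0$ and some bounded function $U$. Then for $r\le1$ the function $H=r^{-1/2}\phi$ satisfies
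\begin{equation}\label{Heq}
(r\partial_r)^2H=\big(\nu_0^2-U+O(\langle\kappa\rangle^2r^2)\big)H .
\end{equation}
Since $\nu_0^2-pm=-\omega^2$, this gives
\begin{equation}\label{amp}
|r\mathbf a'|\lesssim\big(|U-pm|+\langle\kappa\rangle^2r^2\big)|\mathbf a| .
\end{equation}

\begin{lemma}[Approach to the singular solution]\label{approach}
For small $\mu$,
\begin{equation}\label{decay}
|v_{[\mu]}-b|+|r\partial_rv_{[\mu]}|\lesssim(\mu/r)^{\sigma/2},\qquad\mu\le r\le1 .
\end{equation}
Moreover $q=b+2\Re(AX^{-\sigma+i\omega})+o(X^{-\sigma})$ as $X\to\infty$, with $A\neq0$, and this expansion can be differentiated twice.
\end{lemma}
\begin{proof}
Let $\delta>0$. For $X_0$ large and then $\mu$ small, $E$ is close to its minimum $\int_0^bf$ at $r=X_0\mu$. By \eqref{energy}, $|v_{[\mu]}-b|\le\delta$ for $r\ge X_0\mu$. The function
\begin{equation}\label{hphi}
\mu^{-\sigma}(\sinh r)^{\sigma+\frac12}(v_{[\mu]}-b)
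\end{equation}
solves \eqref{schr} with $\ell=0$, $\lambda=0$, and $U$ replaced by $(v^p-b^p)/(v-b)=pm+O(|v-b|)$. Its amplitude at $X_0\mu$ is $O(1)$. For $\delta$ small, \eqref{amp} bounds the amplitude by $C(r/\mu)^{\sigma/2}$, which is \eqref{decay}.

The amplitude of $X^{\sigma+1/2}(q-b)$ satisfies \eqref{amp} for all $X\ge1$, without the term in $r^2$. The same argument gives $|q-b|\lesssim X^{-\sigma/2}$. A second use of \eqref{amp} then shows that the amplitude has a nonzero limit $(A,\bar A)$. The second derivative is given by the equation for $q$.
\end{proof}

\begin{proposition}[Interior solutions]\label{neck}
Let $\mu\to0$, with $\kappa$ in a compact set. Let $\phi$ solve \eqref{schr} with $\ell=0$ and $|U-pm|\lesssim(\mu/r)^{\sigma/2}$ on $[\mu,1]$. Suppose that $\mu^{-1/2}\phi(\mu X)$ converges in $C^1_{\rm loc}(0,\infty)$ to a function whose amplitude tends to $(A_*,\bar A_*)$ at infinity. Then for $X_0\mu\le r\le1$,
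\begin{equation}\label{neck1}
\mathbf a(r)=(A_*\mu^{-i\omega},\bar A_*\mu^{i\omega})+O(r^2)+o_{X_0\to\infty}(1)+o_{\mu\to0}(1),
\end{equation}
where the last limit is taken with $X_0$ fixed. Furthermore
\begin{equation}\label{neck2}
\phi-A_*\mu^{-i\omega}E^{i\omega}_\kappa-\bar A_*\mu^{i\omega}E_\kappa^{-i\omega}\to0\quad\text{in }C^1_{\rm loc}((0,1]).
\end{equation}
\end{proposition}
\begin{proof}
At $r=X_0\mu$, \eqref{neck1} is the hypothesis. By \eqref{amp}, $|\mathbf a(r)-\mathbf a(X_0\mu)|\lesssim X_0^{-\sigma/2}+r^2$, which gives \eqref{neck1}. Along any sequence we may assume that $\kappa$ converges, that $A_*\mu^{-i\omega}\to B$, and that $\phi$ converges in $C^1_{\rm loc}((0,1])$. The limit solves the equation with $U=pm$ and has amplitude $(B,\bar B)+O(r^2)$. So it equals $BE^{i\omega}_\kappa+\bar BE^{-i\omega}_\kappa$.
\end{proof}

The proposition applies to the function \eqref{hphi}, with $A_*=A$. It also applies to the radial regular solution $\phi_\kappa$ around $u_{[\mu]}$, which we normalize by $\mu^{-1/2}\phi_\kappa(\mu X)\sim\alpha X^{(d-1)/2}$ as $X\to0$. Indeed, by continuous dependence,
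\begin{equation}\label{innerlin}
X^{-\frac{d-1}2}\mu^{-\frac12}\phi_\kappa(\mu X)\to\Lambda Q\quad\text{in }C^1_{\rm loc}([0,\infty)).
\end{equation}
Since $X^{(d-1)/2}\Lambda Q=X^{\sigma+3/2}q'$, we have in this case $A_*=A_1:=(i\omega-\sigma)A$. For $\lambda=0$,
\begin{equation}\label{dmu}
\phi_\kappa=\mu^{-\sigma}(\sinh r)^{\sigma+\frac12}(-\mu\partial_\mu v_{[\mu]}).
\end{equation}

\section{The matching}\label{S5}

\begin{proof}[Proof of Theorem \ref{T1}]
\textbf{Step 1} (Matching). In this step $\lambda=0$. The points $(v^\varepsilon,(v^\varepsilon)')(2)$ form a smooth curve through $(b,0)$, tangent to $(F_{-\sigma},F_{-\sigma}')(2)\ne0$. Near $(b,0)$ this curve is the zero set of a smooth function $\mathcal G$ whose differential at $(b,0)$ is
$$(h,h')\mapsto\Wr\big(J^{i\omega}_\kappa,(\sinh r)^{\sigma+\frac12}h\big)\big|_{\xi=2}.$$
Let $g(\mu)=\mu^{-\sigma}\mathcal G\big((v_{[\mu]},v_{[\mu]}')(2)\big)$. By \eqref{decay} and Proposition \ref{ext}, for small $\mu$ the solution $u_{[\mu]}$ is smooth up to $\rho=1$ if and only if $g(\mu)=0$. Apply \eqref{neck2} to \eqref{hphi} and \eqref{dmu}. With $B_0=A\,\Wr(J^{i\omega}_\kappa,E_\kappa^{i\omega})$, which is nonzero by \eqref{wr}, we get
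$$g=2\Re(B_0\mu^{-i\omega})+o(1),\qquad-\mu g'=2\Re(i\omega B_0\mu^{-i\omega})+o(1).$$
So the small zeros of $g$ form one sequence $\mu_n$, and $\omega\log(1/\mu_n)-n\pi$ converges. We are still free to shift the index $n$.

Let $u_n$ be $u_{[\mu_n]}$, continued by the corresponding $v^{\varepsilon_n}$. Here $\varepsilon_n\ne0$ and $\varepsilon_n\to0$. So $u_n$ is smooth and positive on $\R^d$, and $v_n=\rho^\alpha u_n\to b$ uniformly in $|\xi-1|<\frac85$. This proves (iii). It also proves (i): use \eqref{inner} for $\rho\le X_0\mu_n$, and note that $v_n$ and $q(\rho/\mu_n)$ are both close to $b$ for $\rho\ge X_0\mu_n$.

\textbf{Step 2} (Counting the zeros). Let $z_0=1-\sigma$, which corresponds to $\lambda=1$. For this value $\phi_\kappa$ is a multiple of $(\sinh r)^{-\kappa}v_n'(\xi)$. Also $v_n'/\varepsilon_n$ tends to a nonzero multiple of $F_{z_0}$ in $C^\infty_{\rm loc}([0,\infty))$. Let $r_0$ be admissible for $z_0$. Comparing \eqref{neck2} with \eqref{Jas}, we see that $\omega\log(r_0/\mu_n)+\arg A_1$ is within $o(1)$ of $\pi\Z$. Choose $X_0$ with $\omega\log X_0+\arg A_1\in\pi\Z$.

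Let $\lambda$ be real and lie in a fixed compact set. Take $X_0$ large, $r_0$ small, and then $n$ large. The zeros of $\phi_\kappa$ are the points where the angle $\omega\log r+\arg a_+$ lies in $\frac\pi2+\pi\Z$, and the angle increases at these points. By \eqref{innerlin} on $(0,X_0\mu_n]$ and \eqref{neck1} on $[X_0\mu_n,r_0]$, the number of zeros of $\phi_\kappa$ in $(0,r_0]$ is
\begin{equation}\label{Zn}
Z_n(r_0)=\#\{X<X_0:\Lambda Q(X)=0\}+\Big(\text{the integer nearest to }\frac\omega\pi\log\frac{r_0}{X_0\mu_n}\Big).
\end{equation}
This number does not depend on $\lambda$, and $Z_{n+1}(r_0)=Z_n(r_0)+1$.

On $0\le\xi\le\coth r_0$, the zeros of $F_{z_0}$ other than $\xi=1$ are simple and interior. With Proposition \ref{ext}(i), it follows that $v_n'$ and $F_{z_0}$ have the same number of zeros on each side of $\xi=1$, and the same order at $\xi=1$. So $\Lambda u_n$ has $Z_n(r_0)+I(z_0,r_0)$ zeros in $0<\rho<1$. We shift the index so that
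\begin{equation}\label{index}
Z_n(r_0)+I(z_0,r_0)=n-K .
\end{equation}
Lemma \ref{zeros}(i) gives the rest of (ii), since $K\le1$ when $s_c<\frac72$.
\end{proof}

We record three bounds which are uniform in $n$:
\begin{equation}\label{unif}
|\nabla^j(u_n^{p-1})|\lesssim_j\rho^{-2-j},\qquad0\le U\lesssim\min(1,\rho^2/\mu_n^2),\qquad-u_n'\simeq\rho\,(\mu_n+\rho)^{-\alpha-2}.
\end{equation}
For $\rho\le X_0\mu_n$ they follow from \eqref{inner}, $Q'<0$ and $Q''(0)<0$. For $X_0\mu_n\le\rho\le\frac12$ they follow from \eqref{decay} and from \eqref{veq}, which bounds all $(\rho\partial_\rho)^jv_n$. For $\rho\ge\frac12$ they follow from $v_n\to b$ in $C^\infty(0\le\xi\le2)$.

\section{Unstable modes of the linearized operator}\label{S6}

In this section $u=u_n$ with $n$ large. A \emph{mode of degree $\ell$} is a nonzero solution $\psi_0\in C^\infty(\overline B_1)$ of \eqref{mode} which is a function of $\rho$ times a spherical harmonic of degree $\ell$. It has a \emph{Jordan chain} if $\mathcal A_\lambda\psi_1+(\partial_\lambda\mathcal A_\lambda)\psi_0=0$ for some smooth $\psi_1$ of the same form. At the regular singular point $\rho=1$, formal power series solutions converge and flat solutions vanish. So a mode extends uniquely to a smooth solution on $\R^d$.

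\subsection{The Jost function}
By Proposition \ref{ext}, $W_\ell=\sum_{j\ge1}w_j\zeta^j$ is holomorphic in $|\zeta|\le\frac13$, and it converges there to $(\gamma_\ell^2-\frac14)/\sinh^2r$ as $n\to\infty$. Define a solution of \eqref{schr} by
\begin{equation}\label{jost}
J_\kappa=\frac{e^{-\kappa r}}{\Gamma(1+\kappa)}\sum_{j\ge0}g_j\zeta^j,\qquad g_0=1,\qquad4j(j+\kappa)g_j=\sum_{i=1}^jw_ig_{j-i}.
\end{equation}
By induction $(1+\kappa)_jg_j$ is a polynomial in $\kappa$, so $g_j/\Gamma(1+\kappa)$ is entire. The numbers $G_j=(\frac3{10})^j|g_j|$ satisfy
\begin{equation}\label{major}
j\,|j+\kappa|\,G_j\lesssim_\ell\max_{i<j}G_i .
\end{equation}
Hence the series converges for $|\zeta|\le\frac14$ and $J_\kappa$ is entire in $\kappa$. Also $J_\kappa\to J_\kappa^{\gamma_\ell}$ as $n\to\infty$, locally uniformly in $\kappa$. We set
$$D_\ell(\lambda)=\Wr(J_\kappa,\phi_\kappa).$$

\begin{lemma}[Modes and zeros of $D_\ell$]\label{jostlem}
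\emph{(i)} If there is a mode of degree $\ell$ at $\lambda_*$, then $D_\ell(\lambda_*)=0$. If it has a Jordan chain, then $D_\ell'(\lambda_*)=0$ as well.

\noindent\emph{(ii)} If $D_\ell(\lambda)=0$ and $J_\kappa\not\equiv0$, there is a mode of degree $\ell$ at $\lambda$.

\noindent\emph{(iii)} The zeros of $D_\ell$ with $\Re\kappa>0$ are real and simple. They correspond to the eigenvalues $-\kappa^2$ of the Friedrichs extension of $\mathcal H_\ell$ in $L^2(0,\infty)$.
\end{lemma}
\begin{proof}
(i) Let $\phi=e^{-\kappa r}g(\zeta)$ with $g$ smooth up to $\zeta=0$. Then $(\mathcal H_\ell+\kappa^2)\phi=e^{-\kappa r}\zeta h(\zeta)$ with $h$ smooth. For $\Re\kappa>0$, Green's formula gives
$$\Wr(J_\kappa,\phi)\big|_{r=1}=\frac12\int_0^{e^{-2}}\sum_{j\ge0}(1+\kappa)_jg_j\,\frac{\zeta^{\kappa+j}}{\Gamma(1+\kappa+j)}\,h(\zeta)\,d\zeta .$$
The distributions $\zeta_+^{\kappa+j}/\Gamma(1+\kappa+j)$ are entire in $\kappa$. So the identity holds for all $\kappa$, if the integral is read as a distributional pairing.

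We apply it to $\phi=(\cosh r)^{-\kappa}\rho^{(d-1)/2}\big(\psi_0+(\lambda-\lambda_*)\psi_1\big)$. For a mode take $\psi_1=0$ and $i=1$, and for a Jordan chain take $i=2$. Then $h=O((\lambda-\lambda_*)^i)$ in $C^\infty$, so $\Wr(J_\kappa,\phi)=O((\lambda-\lambda_*)^i)$ at $r=1$. Green's formula on $(0,1)$ gives the same bound for $\Wr(\phi_\kappa,\phi)$. Since $(\phi,\phi')(1)\ne0$ at $\lambda_*$, we get $D_\ell=O((\lambda-\lambda_*)^i)$.

(ii) Here $\phi_\kappa$ is a multiple of $J_\kappa$, and $(\cosh r)^\kappa J_\kappa$ is analytic in $\zeta=\frac{1-\rho}{1+\rho}$ at $0$.

(iii) For $\Re\kappa>0$, $J_\kappa$ spans the solutions that are square integrable at infinity, and $\mathcal H_\ell$ is self-adjoint. At a zero, Green's formula gives $|D_\ell'|=2\kappa\,|\int_0^\infty J_\kappa\phi_\kappa\,dr|\ne0$.
\end{proof}

\subsection{Dissipativity for large angular momentum}

\begin{lemma}\label{largel}
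There is $\ell_0$, independent of $n$, such that no mode with $\Re\lambda\ge0$ has degree $\ell>\ell_0$.
\end{lemma}
\begin{proof}
Fix an integer $k>s_c$. Let $\psi$ be such a mode, extended to $\R^d$. Put $H=-\Delta-pu_n^{p-1}$ and $\Omega=(\Lambda+\lambda)\psi$, so that $(\Lambda+\lambda+1)\Omega=-H\psi$. Equation \eqref{Feq} is regular at $\xi=0$. Hence $\nabla^j\psi=O(\rho^{-\alpha-j})$ and $\nabla^j\Omega=O(\rho^{-\alpha-1-j})$ at infinity, which justifies the integrations by parts below. Pair the two equations in $L^2(\R^d)$ with $H^k\psi$ and $H^{k-1}\Omega$, and add the real parts. The cross terms cancel:
\begin{equation}\label{ident}
\Re\big((\Lambda+\lambda)\psi,H^k\psi\big)+\Re\big((\Lambda+\lambda+1)\Omega,H^{k-1}\Omega\big)=0 .
\end{equation}

Let $(g,j)$ be $(\psi,k)$ or $(\Omega,k-1)$, and let $\ell\ge2k$. The components of $\nabla^ig$ contain only harmonics of degree at least $\ell-i$. The Poincar\'e inequality on spheres therefore gives
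$$\|\rho^{i-j}\nabla^ig\|_{L^2}\lesssim\ell^{\,i-j}\|\nabla^jg\|_{L^2},\qquad0\le i\le j .$$
By \eqref{unif}, both $H^j-(-\Delta)^j$ and $[H^j,\Lambda]-2j(-\Delta)^j$ have the form $\sum_{|\beta|\le2j-2}c_\beta\partial^\beta$, with $|\nabla^ic_\beta|\lesssim\rho^{|\beta|-2j-i}$. Integrate by parts until at most $j$ derivatives fall on each factor. Each term $(c_\beta\partial^\beta g,g)$ is then $O(\ell^{-2})\|\nabla^jg\|^2$. As $\Lambda^*=-\Lambda-2s_c$, we obtain
$$(g,H^jg)=(1+O(\ell^{-2}))\|\nabla^jg\|^2,\qquad\Re(\Lambda g,H^jg)=(j-s_c+O(\ell^{-2}))\|\nabla^jg\|^2 .$$
For large $\ell$ the terms of \eqref{ident} containing $\Re\lambda$ are nonnegative, so
$$(k-s_c-C\ell^{-2})\big(\|\nabla^k\psi\|^2+\|\nabla^{k-1}\Omega\|^2\big)\le0 .$$
Thus $\psi$ is a polynomial that decays at infinity, and $\psi=0$.
\end{proof}

\subsection{High frequencies}
From now on $\ell\le\ell_0$. Let $\kappa_1=\frac12-\sigma$, which corresponds to $\lambda=1$. By \eqref{sym} and \eqref{unif}, the function
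$$\varphi=-(\cosh r)^{-\kappa_1}\rho^{\frac{d-1}2}u_n'(\rho)$$
is a positive solution of $(\mathcal H_1+\kappa_1^2)\varphi=0$. Therefore
\begin{equation}\label{lower}
\mathcal H_\ell\ge\mathcal H_1\ge-\kappa_1^2\qquad\text{for }\ell\ge1 .
\end{equation}

\begin{lemma}[No concentration at the origin]\label{origin}
There is $c>0$ such that, for all $\kappa\in\mathbb C$ and $r\le c/\langle\kappa\rangle$,
\begin{equation}\label{noconc}
\int_0^r|\phi_\kappa|^2\lesssim r\big(|\phi_\kappa(r)|^2+r^2|\phi_\kappa'(r)|^2\big).
\end{equation}
On the same interval $g=\phi_\kappa/\varphi$ satisfies $g=g(0)(1+O(\langle\kappa\rangle^2r^2))$ if $\ell=1$, and $|g|$ is nondecreasing if $\ell\ge2$.
\end{lemma}
\begin{proof}
Let $\ell=0$ and $H=r^{-1/2}\phi_\kappa$. By \eqref{unif}, the coefficient in \eqref{Heq} has positive real part for $r\le c\mu_n$. There $|H|^2$ is convex in $\log r$ and tends to $0$ at the origin, so it increases. For $c\mu_n\le r\le c/\langle\kappa\rangle$, by \eqref{amp} and \eqref{decay}, $|\mathbf a|$ varies only by a bounded factor. Hence $|H(r')|\lesssim|H(r)|+r|H'(r)|$ for all $r'\le r$, and \eqref{noconc} follows.

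Let $\ell\ge1$. By \eqref{unif}, $\varphi\simeq r^{\sigma-\frac12}\big(\frac r{\mu_n+r}\big)^{\alpha+2}$ on $(0,1]$. Since $\sigma>0$, this gives $\int_0^r\varphi^2\lesssim r\varphi(r)^2$. We have
$$(\varphi^2g')'=\Big(\frac{\nu_\ell^2-\nu_1^2}{\sinh^2r}+\kappa^2-\kappa_1^2\Big)\varphi^2g,\qquad\varphi^2g'\to0\text{ as }r\to0 .$$
For $\ell=1$ we get $|g'(r)|\lesssim\langle\kappa\rangle^2r\sup_{(0,r)}|g|$, which gives the expansion of $g$. For $\ell\ge2$ the bracket has positive real part, so $\varphi^2(|g|^2)'$ increases from $0$. In both cases $\sup_{(0,r)}|g|\lesssim|g(r)|$, and \eqref{noconc} follows.
\end{proof}

\begin{lemma}[No high frequency resonances]\label{high}
There is $M$, independent of $n$, such that $D_\ell$ has no zero with $\Re\lambda\ge0$ and $|\Im\lambda|\ge M$.
\end{lemma}
\begin{proof}
Consider such a zero. By Lemma \ref{jostlem}(iii), $-\sigma-\frac12\le\Re\kappa\le0$. The function $\phi=\Gamma(1+\kappa)J_\kappa$ is a multiple of the regular solution. Write
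$$\phi=c_-e^{-\kappa r}+c_+e^{\kappa r},\qquad\phi'=\kappa(-c_-e^{-\kappa r}+c_+e^{\kappa r}).$$
By \eqref{major}, $(c_-,c_+)=(1,0)+O(1/|\kappa|)$ at $r=1$. On $(0,1]$ the exponentials are bounded and $|W_\ell|\lesssim r^{-2}$, so $|c_\pm'|\lesssim|\kappa|^{-1}r^{-2}(|c_-|+|c_+|)$. At $r_*=X_1/|\kappa|\le1$ we therefore have $(c_-,c_+)=(1,0)+O(1/X_1)$. Fix $X_1$ large. For $M$ large we get
$$|\phi(r_*)|+|\kappa|^{-1}|\phi'(r_*)|\lesssim1,\qquad|\Im(\bar\phi\phi')(r_*)|\ge\tfrac12|\Im\kappa| .$$
Since $W_\ell$ is real,
$$\Im(\bar\phi\phi')(r_*)=2\Re\kappa\,\Im\kappa\int_0^{r_*}|\phi|^2,\qquad\text{hence}\qquad\int_0^{r_*}|\phi|^2\ge\frac1{4\sigma+2}.$$
On the other hand $|W_\ell+\kappa^2|\lesssim|\kappa|^2$ on $[c/\langle\kappa\rangle,r_*]$. Gronwall's lemma bounds $|\phi|+|\phi'|/|\kappa|$ on this interval by a constant depending on $X_1$. With \eqref{noconc} we obtain $\int_0^{r_*}|\phi|^2\lesssim_{X_1}1/|\kappa|$. This is a contradiction for $M$ large.
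\end{proof}

\subsection{Counting the modes}

\begin{proposition}\label{count}
For large $n$, the modes with $\Re\lambda\ge0$ are those in \eqref{sym} and $n$ radial modes, at points $1<\lambda_{n,1}<\dots<\lambda_{n,n}$. None of them has a Jordan chain. Moreover $\lambda_{n,j}\to\lambda_j$.
\end{proposition}
\begin{proof}
By Lemma \ref{largel} we only consider $\ell\le\ell_0$. By Lemma \ref{high}, Lemma \ref{jostlem}(iii) and \eqref{lower}, the zeros of $D_\ell$ with $\Re\lambda\ge0$ and $\ell\ge1$ lie in a compact set independent of $n$. We also note that, by \eqref{decay}, $\varphi$ converges locally on $(0,1]$ to a function $\alpha b\,r^{\frac12+\gamma_1}(1+O(r^2))$.

\textbf{Step 1} ($\ell\ge2$). Suppose that $D_\ell$ has a zero with $\Re\lambda\ge0$ for infinitely many $n$. Along a subsequence the zeros converge to some $\lambda$. Normalize $\phi_\kappa=\varphi g$ by $g(r_1)=1$, with $r_1$ small and fixed. By Lemma \ref{origin}, $|g|\le1$ on $(0,r_1]$. So a subsequence of $\phi_\kappa$ converges to a nonzero solution of the limit equation which is $O(r^{1/2+\gamma_1})$. By \eqref{gam} it is a multiple of $E_\kappa^{\gamma_\ell}$. Passing to the limit in $D_\ell=0$ and using \eqref{wr}, we get $1/\Gamma(\lambda-\sigma+\gamma_\ell)=0$. This is impossible, because $\Re\lambda\ge0$ and $\gamma_\ell>\sigma$.

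\textbf{Step 2} ($\ell=1$). Normalize by $g(0)=1$. By Lemmas \ref{origin} and \ref{fund}, $\phi_\kappa\to\alpha bE_\kappa^{\gamma_1}$, locally uniformly in $\kappa$. So $D_1$ converges locally uniformly to a nonzero multiple of $1/\Gamma(\lambda-1)$. By Hurwitz's theorem, the zeros of $D_1$ with $\Re\lambda\ge0$ are at most one simple zero near $1$ and one near $0$. The three functions in \eqref{sym} are nonzero, since $u_n(0)>0>u_n''(0)$. Hence these zeros are exactly $1$ and $0$.

\textbf{Step 3} ($\ell=0$, bounded eigenvalues). The sequence $(-1)^n\mu_n^{-i\omega}$ converges. By \eqref{neck2} and \eqref{wr}, locally uniformly in $\lambda$,
$$(-1)^nD_0(\lambda)\to D_\infty(\lambda)=\frac B{\Gamma(z+i\omega)}+\frac{\bar B}{\Gamma(z-i\omega)},\qquad B\ne0 .$$
The Weierstrass product shows that, for every real $x$, $|\Gamma(x+iy)|^{-1}$ is strictly increasing in $|y|$. At a zero of $D_\infty$ we thus have $|\Im z+\omega|=|\Im z-\omega|$, so $z$ is real. On the real axis $D_\infty$ is a positive function times $\cos(\arg B-\Theta(z))$. Also $D_\infty(1)=0$, because of the mode $\Lambda u_n$. By \eqref{theta}, the zeros of $D_\infty$ are simple and they are the solutions of \eqref{quant} with $j\in\Z$. None lies in $[0,1)$, since $\Theta(1-\sigma)-\Theta(-\sigma)<\pi$.

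Fix $j\ge1$ with $z_j:=\lambda_j-\sigma>\frac12$. By Hurwitz's theorem and Lemma \ref{high}, $D_0$ has exactly $j+1$ zeros in $0\le\Re\lambda\le\frac12(\lambda_j+\lambda_{j+1})$. They are simple, and they are real because $D_0(\bar\lambda)=\overline{D_0(\lambda)}$. We call them $1<\lambda_{n,1}<\dots<\lambda_{n,j}$; then $\lambda_{n,i}\to\lambda_i$. Each one carries a mode, by Lemma \ref{jostlem}(ii) and because $J^{i\omega}_\kappa\not\equiv0$.

\textbf{Step 4} ($\ell=0$, large eigenvalues). The remaining zeros have $\kappa>0$. They correspond to the eigenvalues of $\mathcal H_0$ below the one given by $\lambda_{n,j}$. By Sturm's oscillation theorem, their number is the number of zeros in $(0,\infty)$ of $\phi_\kappa$ at $\lambda=\lambda_{n,j}$.

Let $r_0$ be small and admissible for $z_0$. By \eqref{quant} it is admissible for $z_j$ too. By \eqref{Zn} there are $Z_n(r_0)$ zeros in $(0,r_0]$. On $[r_0,\infty)$, $\phi_\kappa$ is a multiple of $J_\kappa$. As a function of $\zeta$, $e^{\kappa r}J_\kappa$ converges in $C^1$ up to $\zeta=0$, and the limit is nonzero at $\zeta=0$. So there are $I(z_j,r_0)$ zeros in $(r_0,\infty)$. By Lemma \ref{zeros}(ii), $I(z_j,r_0)=I(z_0,r_0)-j+K$. Using \eqref{index}, the total number of zeros of $D_0$ in $(1,\infty)$ is
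$$j+Z_n(r_0)+I(z_j,r_0)=Z_n(r_0)+I(z_0,r_0)+K=n .$$
All the zeros found are simple, so Lemma \ref{jostlem}(i) excludes Jordan chains.
\end{proof}

\section{Growth bounds for the linearized flow}\label{S7}

Fix $n\ge N$; constants may now depend on $n$. A strongly continuous semigroup is quasi-compact if its distance to the compact operators tends to $0$. We use the following facts \cite[Section V.3]{EN}. Quasi-compactness is preserved by compact perturbations of the generator. The generator of a quasi-compact semigroup has finitely many spectral points in $\Re\lambda\ge0$, all of them eigenvalues of finite algebraic multiplicity. The semigroup decays exponentially on the kernel of the associated Riesz projection.

\begin{proof}[Proof of Theorem \ref{T2}]
Solve the free wave equation in the cone $|x|<R(1-t)$ and pass to similarity variables. By finite speed of propagation this defines a strongly continuous semigroup $S_0(\tau)$ on $\mathbb H^k_R$. Consider the seminorm given by $|(\Psi,\Omega)|^2=\|\nabla^k\Psi\|_{L^2(B_R)}^2+\|\nabla^{k-1}\Omega\|^2_{L^2(B_R)}$. The local energy inequality, applied to derivatives of order $k-1$, gives
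$$|S_0(\tau)Y|\le e^{(s_c-k)\tau}|Y| .$$
The kernel of the seminorm is a finite dimensional space of polynomials, and on its orthogonal complement the seminorm is equivalent to the norm. So $S_0$ is quasi-compact. The map $(\Psi,\Omega)\mapsto(0,pu_n^{p-1}\Psi)$ is compact on $\mathbb H^k_R$. Hence the semigroup $S(\tau)$ generated by $\mathcal M$ is quasi-compact. Let $\Pi$ be its Riesz projection for $\Re\lambda\ge0$.

The range of $\Pi$ consists of smooth functions. To see this, let $k'>k$ and let $\Pi'$ be the corresponding projection on $\mathbb H^{k'}_R$. For $Y\in\mathbb H^{k'}_R$ we have $\Pi'Y\in\ran\Pi$ and $S(\tau)(1-\Pi')Y\to0$, so $\Pi Y=\Pi'Y$. Since $\mathbb H_R^{k'}$ is dense and $\Pi$ has finite rank, $\ran\Pi\subset\mathbb H_R^{k'}$.

Projecting on spherical harmonics, eigenfunctions give modes and generalized eigenfunctions give Jordan chains. Conversely, a mode extends smoothly to $\overline B_R$ and gives an eigenfunction. Theorem \ref{T2} now follows from Proposition \ref{count}.
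\end{proof}

Write $\Pi=\Pi_0+\Pi_+$, where $\Pi_0$ belongs to the eigenvalue $0$. For some $\delta>0$ and all $\tau\ge0$,
\begin{equation}\label{growth}
\|S(\tau)(1-\Pi)\|\lesssim e^{-2\delta\tau},\qquad S(\pm\tau)\Pi_0=\Pi_0,\qquad\|S(-\tau)\Pi_+\|\lesssim e^{-\tau}.
\end{equation}

\section{Stability of codimension $n$}\label{S8}

The solution $|x|^{-\alpha}v_n(-t/|x|)$ of \eqref{NLW} is smooth, positive and homogeneous of degree $-\alpha$ on $\{t<|x|/2\}$. Apply to it a boost of small velocity $a$ and a translation. We obtain
$$\Phi_{T,x_0,a}(t,x)=(T-t)^{-\alpha}u_{n,a}\Big(\frac{x-x_0}{T-t}\Big)\simeq(T-t+|x-x_0|)^{-\alpha},$$
which is smooth on $\{t\le T\}\setminus\{(T,x_0)\}$. In similarity variables, a solution $P_n+Y$ in the cone satisfies
\begin{equation}\label{Yeq}
\partial_\tau Y=\mathcal MY+G(Y),\qquad G(Y)=\big(0,(u_n+Y_1)^p-u_n^p-pu_n^{p-1}Y_1\big).
\end{equation}
Since $u_n>0$ on $\overline B_R$ and $k>\frac d2$, the map $G$ is smooth near $0$ in $\mathbb H^k_R$. The points $Y_a=(u_{n,a},\Lambda u_{n,a})-P_n$ are equilibria. By \eqref{sym} and Theorem \ref{T2}, their derivatives in $a$ at $0$ form a basis of $\ran\Pi_0$.

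\begin{proposition}[Stable manifold in the cone]\label{cone}
There is a $C^1$ map $\Xi$ from a neighbourhood of $0$ in $\ker\Pi_+$ to $\ran\Pi_+$, with $\Xi(0)=0$ and $D\Xi(0)=0$, with the following properties. If $Y(0)$ is small and
\begin{equation}\label{graph}
\Pi_+Y(0)=\Xi\big((1-\Pi_+)Y(0)\big),
\end{equation}
then the solution of \eqref{Yeq} is global and $|a|+e^{\delta\tau}\|Y(\tau)-Y_a\|\lesssim\|Y(0)\|$ for some $a$. Conversely, every global solution that stays small enough satisfies \eqref{graph}.
\end{proposition}
\begin{proof}
We use the Lyapunov--Perron method. For small $a\in\R^d$ and $e\in\ker\Pi$, we look for $Y=Y_a+V$ with
$$V(\tau)=S(\tau)e+\int_0^\tau S(\tau-\tau')(1-\Pi)G_a\,d\tau'-\int_\tau^\infty S(\tau-\tau')\Pi G_a\,d\tau',$$
where $G_a=G(Y_a+V(\tau'))-G(Y_a)$. Use the norm $\sup_\tau e^{\delta\tau}\|V(\tau)\|$. By \eqref{growth}, the integral terms are $C^1$ functions of $(a,V)$. They vanish for $V=0$, and their differential vanishes at the origin. The implicit function theorem gives a solution $V$ that is $C^1$ in $(a,e)$. The differential of $(a,e)\mapsto Y_a+V(0)$ at $0$ is an isomorphism onto $\ran\Pi_0\oplus\ker\Pi=\ker\Pi_+$. So the image of this map is locally a graph \eqref{graph}, with the stated bounds.

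Let $Y$ be a global solution with $\sup\|Y\|\le\delta_0$. Let $\tilde Y$ be the solution just constructed that has the same initial component in $\ker\Pi_+$. Put $G_*=G(Y)-G(\tilde Y)$. Since $Y-\tilde Y$ is bounded,
$$(Y-\tilde Y)(\tau)=\int_0^\tau S(\tau-\tau')(1-\Pi_+)G_*\,d\tau'-\int_\tau^\infty S(\tau-\tau')\Pi_+G_*\,d\tau' .$$
By \eqref{growth}, $\sup e^{-\tau/2}\|Y-\tilde Y\|\lesssim\delta_0\sup e^{-\tau/2}\|Y-\tilde Y\|$. So $Y=\tilde Y$ if $\delta_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\textbf{Step 1} (The manifold). For $Z=(Z_1,Z_2)\in\mathbb X$ and $(T,x_0)$ near $(1,0)$, the data in similarity variables are
$$Y(0)=\big(T^\alpha Z_1(x_0+T\,\cdot),\,T^{\alpha+1}Z_2(x_0+T\,\cdot)\big)\big|_{B_R}-P_n .$$
This is a $C^1$ function of $(T,x_0,Z)$ with values in $\mathbb H^k_R$, because $\mathbb X$ controls one more derivative. It vanishes at $(1,0,P_n^D)$. Its derivatives there in $T$ and $x_0$ are the eigenfunctions with first components $\Lambda u_n$ and $\partial_iu_n$. By Theorem \ref{T2} they form a basis of $\ker(\mathcal M-1)$.

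The component of \eqref{graph} in $\ker(\mathcal M-1)$ can thus be solved, locally uniquely, for $(T,x_0)$ as a $C^1$ function of $Z$. There remain $n$ scalar equations for $Z$. Their differentials at $P_n^D$ are independent, as one sees by testing on elements of $C_c^\infty$ that agree on $B_R$ with the $n$ radial eigenfunctions. Their zero set $\Sigma_n$ is a $C^1$ submanifold of codimension $n$. Proposition \ref{cone} gives (b). For data in $\Sigma_n$ it gives a solution in the cone, with $\|Y-Y_a\|\le\epsilon\,(T-t)^\delta$. Here $\epsilon$ is as small as we wish if $\mathcal O$ is small.

\textbf{Step 2} (Intermediate region). We use the following form of the local theory. Take a smooth positive solution on a compact, nondegenerate truncation of the domain of dependence of a ball or an annulus. Data that are $\epsilon$-close to its data in $H^k\times H^{k-1}$ give a solution on the same set, which is $O(\epsilon)$-close on every time slice. This follows from the energy inequality, since $\Phi\mapsto\Phi^p$ is smooth on positive functions in $H^k$. Bounded solutions agree on overlapping domains of dependence.

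Let $0<h\le T$. At time $T-h$ consider the annulus $2h<|x-x_0|<Rh$, and rescale by $h$. The rescaled $\Phi_{T,x_0,a}$ does not depend on $h$, and the rescaled $\Phi$ is $\epsilon h^\delta$-close to it. So $\Phi$ exists on
\begin{equation}\label{shell}
3h\le|x-x_0|\le(R-1)h,\qquad T-h\le t\le T .
\end{equation}
On each time slice of this set, the rescaled difference $\Phi-\Phi_{T,x_0,a}$ and its time derivative are $O(\epsilon h^\delta)$ in $H^k\times H^{k-1}$. The cone and the sets \eqref{shell} cover $\{0\le t<T,\ |x-x_0|\le(R-1)T\}$.

\textbf{Step 3} (Far region). Let $|x'|\ge R_1$ and $c=(\eta_Lu_n)(x')$. Uniformly in $L\ge1$,
$$|\nabla^j(\eta_Lu_n)|+\langle x\rangle|\nabla^j(\eta_L\Lambda u_n)|\lesssim_j\langle x\rangle^{-j}\eta_Lu_n .$$
So on $B(x',4)$ the data of $w=\Phi/c$ are within $O(R_1^{-1})+C_L\|Z-P_n^D\|_{\mathbb X}$ of $(1,0)$ in $H^k\times H^{k-1}$. Also $w_{tt}-\Delta w=c^{p-1}w^p$, with $c^{p-1}\lesssim R_1^{-2}$. Fix $R_1$ large, independently of $R$ and $L$. If $\mathcal O$ is small, the energy inequality shows that $(w,w_t)$ exists and stays close to $(1,0)$ on $B(x',2)$ for $0\le t\le2$.

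For $R\ge2R_1+24$ the three regions cover $[0,T)\times\R^d$. This gives the solution in $C([0,T),H^k\times H^{k-1})$, and Sobolev embedding gives \eqref{pointwise}. The Sobolev norms are estimated in Appendix \ref{AA}.
\end{proof}

\appendix

\section{Behaviour of the Sobolev norms}\label{AA}

Write $\Phi_*=\Phi_{T,x_0,a}$ and $\mathcal E=\Phi-\eta_L\Phi_*$. Let $h_j=2^{-j}T$, and define $j_t$ by $h_{j_t+1}<T-t\le h_{j_t}$. Take $\chi\in C_c^\infty(B_{R/2})$ equal to $1$ on $B_{R/4}$, and put $\chi_j=\chi((x-x_0)/h_j)$. We use the partition
$$1=(1-\chi_0)+\sum_{j=0}^{j_t}(\chi_j-\chi_{j+1})+\chi_{j_t+1}.$$
The last function is supported in the cone, and $\chi_j-\chi_{j+1}$ is supported in \eqref{shell} with $h=h_j$. On the support of $1-\chi_0$, both $\Phi$ and $\eta_L\Phi_*$ are bounded in $H^k$. By scaling, for $0\le s\le k$,
\begin{equation}\label{dyad}
\|\mathcal E\|_{\dot H^s}\lesssim1+\sum_{j\le j_t}h_j^{s_c+\delta-s},\qquad\|\eta_L\Phi_*\|_{\dot H^s}\lesssim1+\sum_{j\le j_t}h_j^{s_c-s}.
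\end{equation}
For $s\ge1$ the time derivatives satisfy the same bounds in $\dot H^{s-1}$. This proves the subcritical statement.

Let $s_c<s\le k$. The function $(1-\eta_L)\Phi_*$ is a symbol of order $-\alpha$, uniformly in $t$, so it is bounded in $\dot H^s$. By \eqref{dyad},
$$\|\Psi\|_{\dot H^s}=(T-t)^{s-s_c}\|\mathcal E-(1-\eta_L)\Phi_*\|_{\dot H^s}\to0 .$$
The same argument applies to $\Omega$.

For $s=s_c$, $\mathcal E$ is bounded. Let $g=\Phi_*(T,\cdot)$ and $g_j=(\chi_j-\chi_{j+1})g$ for $j\in\Z$. Replacing $\Phi_*(t)$ by $g$ in the $j$-th piece costs $O((T-t)/h_j)$. Hence $\Phi=\sum_{j=0}^{j_t}g_j+O(1)$ in $\dot H^{s_c}$. As $g$ is homogeneous of degree $-\alpha$ about $x_0$, the product $(g_i,g_j)_{\dot H^{s_c}}=c_{i-j}$ depends only on $i-j$. It decays exponentially, as we see by pairing $\dot H^{s_c+\sigma/2}$ with $\dot H^{s_c-\sigma/2}$. Thus
$$\Big\|\sum_{j=0}^{j_t}g_j\Big\|^2_{\dot H^{s_c}}=j_t\sum_{i\in\Z}c_i+O(1),\qquad\sum_{i\in\Z}c_i=\int_{1\le|\theta|\le2}|\theta|^{2s_c}|\hat g(\theta)|^2d\theta>0 .$$
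Since $j_t\sim|\log(T-t)|/\log2$, this proves the claim for $\Phi$.

The same proof applies to $\Phi_t$ in $\dot H^{s_c-1}$, provided $\partial_t\Phi_*(T,\cdot)\not\equiv0$. For $a=0$ this function is $-v_n'(0)|x-x_0|^{-\alpha-1}$, and $v_n'(0)\ne0$ because $F_{1-\sigma}(0)>0$. By continuity it remains nonzero for small $a$. This completes the proof of Theorem \ref{T3}.

\section{Necessity of the restrictions}\label{AB}

We prove Theorem \ref{T4}. We may assume $u(0)>0$. In this appendix $t$ is defined by $\xi=\cosh t$, and a dot denotes $d/dt$. Equations \eqref{veq} and \eqref{energy} become
\begin{equation}\label{osc}
\ddot v-2\sigma\coth t\,\dot v+f(v)=0,\qquad E=\tfrac12\dot v^2+\int_0^vf,\qquad\dot E=2\sigma\coth t\,\dot v^2 .
\end{equation}
As $t\to\infty$ we have $v\sim ce^{-\alpha t}$ and $E\uparrow0$. The zeros of $\Lambda u$ in $(0,1)$ are the critical points of $v$ in $t>0$.

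\begin{proof}[Proof of (i)]
The condition $p\ge p_{JL}$ means that $f'(b)\le\sigma^2$. By convexity, $0<-f(v)\le\sigma^2(b-v)$ on $(0,b)$. Put $w=-\dot v$. For large $t$ the orbit lies in the triangle $0<v<b$, $0<w<\sigma(b-v)$. Let $t$ decrease, so that $v$ increases. On the side $w=0$ we have $-\dot w=-f(v)>0$. On the side $w=\sigma(b-v)$ we have
$$-\frac d{dt}\big(w-\sigma(b-v)\big)=-2\sigma w\coth t-f(v)+\sigma w<0 .$$
The equilibrium $(b,0)$ is not reached at any $t>0$. So the orbit stays in the triangle, and $\dot v$ does not vanish.
\end{proof}

For (ii) we use that the profiles become towers of solitons as $p\downarrow p_S$, a phenomenon known for elliptic problems \cite{DDM}. The additional instability moves the outer soliton relative to the others.

\begin{proof}[Proof of (ii)]
Let $\sigma<\frac12$ and $n=2j-1$ with $j\ge2$. The critical points of $v$ in $t\ge0$ are alternately minima with $v<b$ and maxima with $v>b$. The first is $t=0$, and the last is a maximum. By \cite[Theorem 1.1]{DD} there is a positive analytic profile on $[0,1]$ such that $v-b$ has exactly $2j$ zeros in $t>0$. It has exactly $n$ critical points in $t>0$. This proves existence.

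Take any profile as in the statement. Lemma \ref{jostlem} applies to it. We have $\kappa_1>0$, so $\Lambda u$ gives an $L^2$ eigenfunction of $\mathcal H_0$ with $n$ zeros. Sturm's theorem gives $n$ radial eigenvalues $\lambda>1$. We now let $\sigma\to0$, so that $\alpha\to\frac{d-2}2>1$. Let $t_1<\dots<t_j$ be the maxima of $v$; the point $t=0$ is a minimum.

\textbf{Step 1} (Shape of the profile). Since $E<0$, $v$ and $\dot v$ are bounded. Integrating $\frac d{dt}(\dot v\sinh^{-2\sigma}t)=-f(v)\sinh^{-2\sigma}t$ from $0$ gives $|\dot v|\coth t\lesssim1$. So the friction term in \eqref{osc} is $O(\sigma)$. The total variation of $v$ is $O(j)$, hence $0<-E\le-E(0)\lesssim\sigma$, and
$$\dot v^2=mv^2-\tfrac2{p+1}v^{p+1}+O(\sigma).$$
After $t_j$ the solution crosses $[b/4,b/2]$ with speed $\gtrsim1$. So $-E\gtrsim\sigma$ on $[0,t_j]$. Therefore $v\gtrsim\sqrt\sigma$ on $[0,t_j]$, and $v\simeq\sqrt\sigma$ at the minima.

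Let $C$ be large, and consider times in $[0,t_j]$. Where $C\sqrt\sigma\le v\le1/C$, the ratio $|\dot v|/v$ is close to $\alpha$. Each passage through $\{v\le C\sqrt\sigma\}$ takes time $O_C(1)$, since $\ddot v\gtrsim\sqrt\sigma$ and $|\dot v|\lesssim_C\sqrt\sigma$ there. Each passage through $\{v\ge1/C\}$ takes time $O_C(1)$, since $v(t_i+\cdot)$ converges to the homoclinic orbit of the equation without friction. With $\mathsf L=\log(1/\sigma)$ we conclude that
\begin{gather*}
t_1=\frac{\mathsf L}{2\alpha}+o(\mathsf L),\qquad t_2=\frac{3\mathsf L}{2\alpha}+o(\mathsf L),\\
v(t)=e^{-\alpha\min(t-t_1,\,t_2-t)+o(\mathsf L)}\quad\text{on }[t_1,t_2].
\end{gather*}

\textbf{Step 2} (The translation mode). Let $\varphi=-(\cosh r)^{-\kappa_1}\rho^{(d-1)/2}u'$. It is an $L^2$ eigenfunction of $\mathcal H_1$ with eigenvalue $-\kappa_1^2$. Put $h=\rho^{\alpha+1}|u'|=|\alpha v+\dot v\coth t|$. For $t\ge1$ we have $\rho\simeq e^{-t}$, $|dr|\simeq e^{-t}dt$ and $\varphi^2|dr|\simeq e^{-2\sigma t}h^2dt$. So $\varphi^2$ has mass $\gtrsim1$ in each of the regions $|t-t_1|\le1$ and $|t-t_2|\le1$.

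The divergence form of \eqref{profile} is
$$\big(\rho^{d-1}(1-\rho^2)^{\frac12-\sigma}u'\big)'=\rho^{d-1}(1-\rho^2)^{-\frac12-\sigma}\big(\alpha(\alpha+1)u-u^p\big).$$
Integrating from the origin, we get for $t\ge1$
$$h(t)\lesssim\int_t^\infty e^{-\alpha(t'-t)}\big(v(t')^p+e^{-2t'}\big)dt' .$$
Let $t_*=t_1+\mathsf L/(2\alpha+2)$. Since $p\alpha=\alpha+2$, Step 1 gives on $[t_*,t_*+1]$
$$e^th\le e^{t_*+o(\mathsf L)}\big(e^{-(\alpha+2)(t_*-t_1)}+e^{-\alpha(t_2-t_*)}\big)+Ce^{-t_*}\le\sigma^{\frac12-\frac1{2\alpha}+o(1)}+Ce^{-t_*}\to0 .$$

\textbf{Step 3} (A second bound state). Let $\chi$ be a fixed smooth function of $t-t_*$, equal to $0$ for $t\le t_*$ and to $1$ for $t\ge t_*+1$. For $\phi=(c_1+c_2\chi)\varphi$, Step 2 gives $\|\phi\|_{L^2}^2\gtrsim|c_1|^2+|c_2|^2$ and
$$\big((\mathcal H_1+\kappa_1^2)\phi,\phi\big)=|c_2|^2\int(\partial_r\chi)^2\varphi^2dr\lesssim|c_2|^2\sup_{[t_*,t_*+1]}(e^th)^2=o(1)\|\phi\|^2_{L^2}.$$
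The essential spectrum of $\mathcal H_1$ is $[0,\infty)$ and $\kappa_1\to\frac12$. By the min-max principle, $\mathcal H_1$ has at least two negative eigenvalues when $\sigma$ is small. They are simple, so one of them is $-\kappa^2$ with $0<\kappa\ne\kappa_1$. By Lemma \ref{jostlem} it gives $d$ independent modes of degree one, with $\lambda=\kappa+\sigma+\frac12>\frac12$ and $\lambda\ne1$.

Finally, $K=0$ for small $\sigma$. If $N(d,p)\le n$, then $u_n$ would be a profile as above, contradicting Theorem \ref{T2}. So $N(d,p)>n$ for $p$ close to $p_S$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} M. Abramowitz, I. Stegun, \emph{Handbook of mathematical functions}, National Bureau of Standards, 1964.
\bibitem{Bi} P. Bizo\'n, An exact unstable mode of self-similar Yang--Mills solutions in $5+1$ dimensions, arXiv:2611.04861.
\bibitem{BBMW} P. Bizo\'n, P. Breitenlohner, D. Maison, A. Wasserman, Self-similar solutions of the cubic wave equation, \emph{Nonlinearity} 23 (2010); arXiv:0905.3834.
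\bibitem{BMW} P. Bizo\'n, D. Maison, A. Wasserman, Self-similar solutions of semilinear wave equations with a focusing nonlinearity, \emph{Nonlinearity} 20 (2007); arXiv:math/0702156.
\bibitem{CRS} C. Collot, P. Rapha\"el, J. Szeftel, On the stability of type I blow up for the energy super critical heat equation, \emph{Mem. Amer. Math. Soc.} 260 (2019); arXiv:1605.07337.
\bibitem{CGS} E. Csobo, I. Glogi\'c, B. Sch\"orkhuber, On blowup for the supercritical quadratic wave equation, \emph{Anal. PDE} 17 (2024).
\bibitem{DD} W. Dai, T. Duyckaerts, Self-similar solutions of energy-supercritical focusing wave equations in all dimensions, arXiv:2004.08802.
\bibitem{DDM} M. del Pino, J. Dolbeault, M. Musso, ``Bubble-tower'' radial solutions in the slightly supercritical Brezis--Nirenberg problem, \emph{J. Differential Equations} 193 (2003).
\bibitem{DA} R. Donninger, P. C. Aichelburg, Spectral properties and linear stability of self-similar wave maps, arXiv:0710.3703.
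\bibitem{DS} R. Donninger, B. Sch\"orkhuber, On blowup in supercritical wave equations, \emph{Comm. Math. Phys.} 346 (2016).
\bibitem{EN} K.-J. Engel, R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.
\bibitem{GS} I. Glogi\'c, B. Sch\"orkhuber, Co-dimension one stable blowup for the supercritical cubic wave equation, \emph{Adv. Math.} 390 (2021); arXiv:1810.07681.
\bibitem{JL} D. D. Joseph, T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, \emph{Arch. Rational Mech. Anal.} 49 (1973).
\bibitem{KK} I. Kadar, L. Kehrberger, A note on exterior stability of isolated singularity formation for nonlinear wave equations, arXiv:2602.03963.
\bibitem{Kim} J. Kim, On self-similar blow up for energy supercritical semilinear wave equation, arXiv:2211.13699.
\bibitem{Ky} R. Kycia, On self-similar solutions of semilinear wave equations in higher space dimensions, \emph{Appl. Math. Comput.} 217 (2011).
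\bibitem{LSZ} T. Li, Y. Sun, K. Zhang, Nonradial stability of an infinite family of self-similar blow-up profiles for the three-dimensional Keller--Segel equation, arXiv:2609.06479.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, \emph{Invent. Math.} 227 (2022).
\bibitem{Os} M. Ostermann, Stable blowup for focusing semilinear wave equations in all dimensions, arXiv:2304.08187.
\bibitem{SSW} A. Sanwal, B. Sch\"orkhuber, D. Wallauch, Stability of global self-similar solutions to the cubic wave equation and the wave maps equation, arXiv:2607.02493.
\end{thebibliography}

\end{document}
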